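\documentclass{article}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\vol}{vol}

\title{The extremal function for clique immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph contains a $K_t$-immersion if some $t$ of its vertices are pairwise joined by edge disjoint paths. We show, for all large $t$ and all $n\geq t$, that the maximum number of edges in an $n$-vertex graph with no $K_t$-immersion is exactly $(t-2)n-\binom{t-1}{2}$. This improves a bound of roughly $7tn$ due to Gauthier, Le and Wollan, and implies that such graphs can be coloured with fewer than $\frac32t$ colours. We also answer a question of Dvo\v{r}\'ak and Yepremyan in the negative, by showing that minimum degree $1.01t$ does not force a $K_t$-immersion.
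\end{abstract}

\section{Introduction}
How many edges can a graph have before it must contain a large complete graph, in one sense or another? For subgraphs the answer is Tur\'an's theorem. For minors, Mader~\cite{mader68} proved in 1968 that, when $t\leq 7$, more than $(t-2)n-\binom{t-1}{2}$ edges force a $K_t$-minor in a graph with $n\geq t$ vertices. This formula fails for larger $t$, where the right order is $nt\sqrt{\log t}$ and the leading constant was found by Thomason~\cite{thomason}. For subdivisions the right order is $nt^2$, by work of Bollob\'as and Thomason~\cite{BT} and of Koml\'os and Szemer\'edi~\cite{KS}, and the leading constant is the subject of a well-known conjecture (see~\cite{survey}).

We study the remaining classical containment relation. An \emph{immersion} of a graph $H$ in a graph $G$ consists of distinct \emph{branch vertices} of $G$, one for each vertex of $H$, and edge disjoint paths, one for each edge of $H$, joining the corresponding branch vertices. The paths may pass through other branch vertices. All our graphs are simple, and the basic extremal problem is the following.

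\begin{prob}\label{prob:main}
What is the maximum number of edges in an $n$-vertex graph with no $K_t$-immersion?
\end{prob}

For a lower bound, join a clique of order $t-2$ completely to an independent set of order $n-t+2$. This graph has $(t-2)n-\binom{t-1}{2}$ edges. It has no $K_t$-immersion, as only $t-2$ of its vertices have degree at least $t-1$.

\textbf{Colouring.} Much of the interest in Problem~\ref{prob:main} comes from the immersion analogue of Hadwiger's conjecture. Posed by Lescure and Meyniel~\cite{LM} and by Abu-Khzam and Langston~\cite{AL}, it asserts that graphs with no $K_t$-immersion are $(t-1)$-colourable. It is known for $t\leq 7$, where minimum degree $t-1$ already forces the immersion~\cite{LM,DKMO}. In general, Gauthier, Le and Wollan~\cite{GLW} showed that chromatic number at least $3.54t+4$ suffices.

\textbf{Degree conditions.} The first linear bound is due to DeVos, Dvo\v{r}\'ak, Fox, McDonald, Mohar and Scheide~\cite{DDFMMS}, who proved that minimum degree $200t$ forces a $K_t$-immersion. This was lowered to $11t+7$ by Dvo\v{r}\'ak and Yepremyan~\cite{DY} and to $7t+7$ in~\cite{GLW}. The last result gives $(7t+7)n$ in Problem~\ref{prob:main}, and we know of no general bound with a leading constant below $7$. Liu, Wang and Yang~\cite{LWY} obtained an asymptotically optimal result for graphs which exclude a fixed complete bipartite subgraph, using sublinear expanders.

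Here we solve Problem~\ref{prob:main} for all large $t$. It turns out that Mader's formula, though false for large minors, is correct for large immersions.

\begin{theorem}\label{thm:main}
There is some $t_0$ such that, for all $n\geq t\geq t_0$, every $n$-vertex graph with more than $(t-2)n-\binom{t-1}{2}$ edges contains a $K_t$-immersion.
\end{theorem}

\begin{corollary}\label{cor:colour}
For $t\geq t_0$, every graph with no $K_t$-immersion has a vertex of degree at most $2t-5$, and has chromatic number at most $(3t-5)/2$.
\end{corollary}

Our starting point is the method used by Buci\'c and Montgomery~\cite{BM} for the Erd\H{o}s-Gallai cycle decomposition conjecture. They almost decompose an arbitrary graph into robust sublinear expanders, and note that, in the absence of the structure being sought, each expander is not much larger than the relevant degree. Within an expander, they join prescribed pairs by edge disjoint paths through a random vertex set, and they set aside a sparse `skeleton' with which to make the final connections. We use all three ideas. However, an exact result leaves no room for logarithmic losses, or even constant ones. We therefore build a sharp cut condition into our expanders, and find our paths using flows. The main new observation is that, in a minimal counterexample, a uniformly random set of branch vertices lacks edges in exactly the proportion in which the rest of the graph retains its cuts.

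\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
For a graph $G$ and disjoint $X,Y\subseteq V(G)$, we write $|G|$ for the order of $G$, $e(X)$ for the number of edges inside $X$, $e(X,Y)$ for the number between $X$ and $Y$, and $\vol(X)=\sum_{x\in X}d(x)$. We use $d_X(v)$ for the number of neighbours of $v$ in $X$, and $d(u,v)$ for the number of common neighbours of $u$ and $v$. Two distinct non-adjacent vertices form a \emph{missing pair}. A path or flow goes \emph{through} $U$ if all its interior vertices are in $U$. Since every walk contains a path with the same ends, we may use edge disjoint walks to build an immersion. In particular, the immersion relation is transitive.

Logarithms are to base two. We always take $t$ to be large in terms of all the named constants, and $o(\cdot)$ and $O(\cdot)$ refer to $t\to\infty$ with these constants fixed. Throughout, $k=t-2$, and for each integer $x\geq 0$ we set
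\[
g(x)=\sum_{i=0}^{x-1}\max\{k-i,0\}\qquad\text{and}\qquad m(x)=kx-g(x).
\]
Thus $m(x)=\binom x2$ for $x\leq k+1$, and $m(x)=kx-\binom{k+1}{2}$ for $x\geq k$. Note that $m(t)=\binom t2-1$ and $g(x)\geq \frac k2\min\{x,k+1\}$.

\subsection{Proof sketch}
Let $G$ be an $n$-vertex minimal counterexample to Theorem~\ref{thm:main}. Minimality implies that any two large complementary vertex sets have about $t^2/2$ edges between them, and that any vertex with degree close to $t$ lies in a clique of order close to $t$. We reach a contradiction in three steps.

\textbf{i) If $n/t$ is large, then many degrees are close to $t$.} Otherwise, we decompose $G$ into expanders, and find one in which many vertices still have degree noticeably above $t$. We pick slightly more than $t$ of these at random and join almost all pairs of them, which is enough. If the expander is very large then random walks do this, as they rarely collide. If it has $O(t)$ vertices, then we construct a fractional solution and round it.

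\textbf{ii) No degree is close to $t$.} Otherwise, some set $T$ of $t$ vertices has very few missing pairs. We set aside a sparse skeleton containing an immersion of a small clique. A single flow carries both ends of every missing pair to this clique, where they are joined up. The previous step is used to find the skeleton.

\textbf{iii) The remaining case.} Now $n=O(t)$ and all degrees are noticeably above $t$. The graph has about $(n-t)^2/2$ missing pairs, so a random set $T$ of about $t$ vertices has about $(1-t/n)^2t^2/2$ missing pairs. Meanwhile, the large cuts of $G-T$ have at least about $(1-t/n)^2t^2/2$ edges. Hence, if each missing pair is given an equal share of every edge of $G-T$, then the max-flow min-cut theorem provides it with a unit flow. Common neighbours give the small amount of extra room that we need for rounding.

\subsection{Organisation of the paper}
The rest of this section collects the results we quote and the properties of minimal counterexamples. Section~\ref{sec:expansion} deals with expanders, and Section~\ref{sec:random} with paths through random vertex sets. Theorem~\ref{thm:main} and Corollary~\ref{cor:colour} are proved in Section~\ref{sec:proof}. In Section~\ref{sec:final} we make some further remarks and answer the question of Dvo\v{r}\'ak and Yepremyan.

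\subsection{Tools}
Besides the max-flow min-cut theorem, Cheeger's inequality and standard concentration bounds, we use the following four results.

\begin{theorem}[Gauthier, Le and Wollan~\cite{GLW}]\label{thm:glw}
Every graph with minimum degree at least $7s+7$ contains a $K_s$-immersion.
\end{theorem}

\begin{theorem}[Lov\'asz~\cite{lovasz}, Cherkassky~\cite{cherkassky}]\label{thm:lc}
Let $S$ be a set of vertices in an undirected graph with non-negative edge capacities. We can give non-negative weights to the paths which join distinct vertices of $S$ and have no interior vertex in $S$, respecting the capacities, so that the following holds. For each $s\in S$, the total weight of the paths ending at $s$ equals the minimum capacity of a cut separating $s$ from $S\setminus\{s\}$.
\end{theorem}

\begin{theorem}[Kahn~\cite{kahn}]\label{thm:kahn}
For all $\ell$ and $\xi>0$ there is some $\beta>0$ with the following property. Let $w$ be a fractional matching in a hypergraph whose edges have size at most $\ell$. Suppose that, for any two distinct vertices, the edges containing both have total weight at most $\beta$. Then there is a matching of size at least $(1-\xi)\sum_e w(e)$.
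\end{theorem}

\begin{theorem}[Frieze and Kannan~\cite{FK}]\label{thm:fk}
For each $\xi>0$ there is some $q$ such that every graph $H$ has a vertex partition into at most $q$ parts $V_i$, and numbers $d_{ij}\in[0,1]$, for which all disjoint $X,Y\subseteq V(H)$ satisfy
\[
\Big|e(X,Y)-\sum_{i,j}d_{ij}|X\cap V_i||Y\cap V_j|\Big|\leq \xi|H|^2.
\]
\end{theorem}

The next lemma allows us to leave a few pairs unjoined, provided that we have some spare branch vertices.

\begin{lemma}\label{lem:almost}
Let $\gamma>0$. Any graph with at least $(1+\gamma)t$ vertices and at most $\gamma^2t^2/32$ missing pairs contains a $K_t$-immersion.
\end{lemma}
\begin{proof}
At most $\gamma t/2$ vertices lie in more than $\gamma t/8$ missing pairs. Divide the other vertices into a set $T$ of size $t$ and a set $S$ of size at least $\gamma t/2$. For each missing pair $uv$ in $T$ in turn, choose $x\in S$ such that $ux$ and $vx$ are unused edges. This is possible, as each of $u$ and $v$ rules out at most $\gamma t/8$ vertices of $S$.
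\end{proof}

\subsection{Minimal counterexamples}
Call a graph $G$ \emph{$t$-minimal} if it has no $K_t$-immersion, $e(G)=m(|G|)+1$, and $|G|$ is as small as possible subject to this. If Theorem~\ref{thm:main} fails for $t$, then a $t$-minimal graph exists. Part (c) below uses the splitting argument of~\cite{DDFMMS}.

\begin{lemma}\label{lem:minimal}
Let $G$ be an $n$-vertex $t$-minimal graph. Then the following hold.
\begin{enumerate}[label=\emph{(\alph*)}]
\item We have $n>t$, and $G$ has $\binom{n-k}{2}-1$ missing pairs.
\item For every partition $V(G)=X\cup Y$,
\[
e(X,Y)\geq g(|X|)+g(|Y|)-g(n)\geq \tfrac k2\min\{|X|,|Y|,k,n-k\}.
\]
\item Each vertex $v$ has degree at least $t-1$, and lies in a clique of order at least $2t-1-d(v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from the formulae for $m$. By minimality, any graph with $x<n$ vertices which is immersed in $G$ has at most $m(x)$ edges. Applying this to $G[X]$ and $G[Y]$ gives the first inequality in (b), which is trivial if a part is empty. If $|Y|\geq k$ then $g(|Y|)=g(n)$, and the second inequality follows, as it does if $|X|\geq k$. Otherwise, $g(|X|)+g(|Y|)\geq (k+1)n/2$, while $g(n)=(k+1)k/2$.

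For (c), take a maximum matching of missing pairs inside $N(v)$, say with size $j$. Deleting $v$ and adding these pairs as edges gives a graph immersed in $G$. Hence $m(n)+1-d(v)+j\leq m(n)-k$, so $0\leq j\leq d(v)-k-1$. The unmatched neighbours form a clique with $v$, of order $d(v)-2j+1\geq 2t-1-d(v)$.
\end{proof}

\section{Sublinear edge expansion}\label{sec:expansion}
Sublinear expansion was introduced by Koml\'os and Szemer\'edi (see~\cite{KS,survey}). We use an edge version, strengthened at the scale of $t$ vertices.

\begin{defn}
A graph $H$ is a \emph{$(\delta,t)$-expander} if every partition $V(H)=X\cup Y$ with $\vol(X)\leq\vol(Y)$ satisfies
\begin{align}
e(X,Y)&\geq 0.4\,t\min\{|X|,|Y|,t\},\label{eq:E1}\\
e(X,Y)&\geq \frac{\delta\vol(X)}{\log^2(4+\vol(X)/t^2)}.\label{eq:E2}
\end{align}
\end{defn}

Note that \eqref{eq:E1} implies that $H$ has minimum degree at least $0.4t$, if $|H|\geq2$.

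\subsection{Decomposing a graph into expanders}
The following is our version of the decomposition lemma of~\cite{BM}.

\begin{lemma}\label{lem:decomp}
Let $\delta>0$. Every graph $G$ has a vertex partition $V_1,\ldots,V_q$ such that $G[V_i]$ is a $(\delta,t)$-expander whenever $|V_i|\geq 2t$, and at most $4\delta e(G)+0.4\Phi$ edges join different parts, where $\Phi=t\sum_i\min\{|V_i|,t\}$.
\end{lemma}
\begin{proof}
Start with a single part. While some part with at least $2t$ vertices does not induce an expander, split it along a partition violating \eqref{eq:E1} if there is one, and otherwise along a partition violating \eqref{eq:E2}. No split decreases $\Phi$. A split into $X$ and $Y$ increases $\Phi$ by $t\min\{|X|,|Y|,t\}$, as one side has at least $t$ vertices. Thus splits of the first kind cut at most $0.4\Phi$ edges in total.

For a split of the second kind, charge $\delta/\log^2(4+\vol(X)/t^2)$ to each of the $\vol(X)$ edge-ends in $X$, with volumes measured in the part being split. This part satisfies \eqref{eq:E1}, so has volume at least $0.8t^2$. Suppose that an edge-end is charged $s$ times, with the sets $X$ having volumes $z_1,\ldots,z_s$. For each $i<s$, we have $z_{i+1}\leq z_i/2$ and $z_i\geq 0.8t^2$. Its total charge is therefore at most
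\[
\frac\delta4+\sum_{j\geq0}\frac{\delta}{\log^2(4+0.8\cdot 2^j)}\leq 2\delta.
\]
As there are $2e(G)$ edge-ends, these splits cut at most $4\delta e(G)$ edges.
\end{proof}

\subsection{Immersions in large expanders}
We find paths in large expanders using random walks, an approach which goes back to Broder, Frieze and Upfal~\cite{BFU}. The claim in the proof is a standard Nash-type estimate (see, for example,~\cite{GMT}).

\begin{lemma}\label{lem:large}
For all $0<\alpha,\delta\leq 1/4$ there is some $C$ for which the following holds. Let $H$ be a $(\delta,t)$-expander with $N\geq Ct$ vertices and at most $tN$ edges. If at least $N/4$ vertices have degree at least $(1+\alpha)t$, then $H$ contains a $K_t$-immersion.
\end{lemma}
\begin{proof}
We write $o_C(1)$ for a quantity which tends to $0$ as $C\to\infty$, with $\alpha$ and $\delta$ fixed. For $f:V(H)\to\mathbb R$, let $\|f\|^2=\sum_xd(x)f(x)^2$. Let $Pf(x)$ be the average of $f$ over $N(x)$, and let $Q=(I+P)/2$. These operators are self-adjoint contractions for this norm, they preserve the \emph{mass} $\sum_xd(x)f(x)$, and $Q$ is positive semidefinite.

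\begin{claim*}
If $f\geq0$ has mass at most $4t^2$ and $a:=\|f\|^2\geq 128t^4/\vol(H)$, then $\|Qf\|^2\leq(1-\phi^2/8)a$, where $\phi=\delta/\log^2(4+64t^2/a)$.
\end{claim*}
\begin{proof}
Let $h=\max\{f-a/(16t^2),0\}$. Then $\|h\|^2\geq a/2$, and the support of $h$ has volume at most $64t^4/a\leq\vol(H)/2$. Applying \eqref{eq:E2} to the level sets of $h^2$, and then the Cauchy-Schwarz inequality, gives
\[
\phi\|h\|^2\leq\sum_{xy\in E(H)}|h(x)^2-h(y)^2|\leq\Big(2\|h\|^2\sum_{xy\in E(H)}(h(x)-h(y))^2\Big)^{1/2}.
\]
Hence $\sum_{xy}(f(x)-f(y))^2\geq\sum_{xy}(h(x)-h(y))^2\geq\phi^2a/4$. Finally, $\|Qf\|^2\leq\langle f,Qf\rangle=a-\frac12\sum_{xy}(f(x)-f(y))^2$.
\end{proof}

Let $r=\lceil(1+\alpha)t\rceil\leq 2t$, and let $A$ be the set of vertices with degree at least $r$. For each $u\in A$, fix a set $N_u$ of $r-1$ neighbours of $u$. Choose an $r$-set $T\subseteq A$ uniformly at random, and let $p=r/|A|\leq 8t/N$. Set $\sigma(x)=|\{u\in T:x\in N_u\}|$ and $f(x)=\sigma(x)/d(x)$, so that $f$ has mass at most $4t^2$. We have $\E\sigma(x)^2\leq(1+pd(x))\E\sigma(x)$, and so
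\[
\E\|f\|^2\leq r^2\Big(\frac1{0.4t}+p\Big)\leq\frac{40t^2}{C},\qquad\text{while}\qquad \E e(T)\leq p^2tN\leq\frac{64t^2}{C}.
\]
Fix $T$ for which both $\|f\|^2$ and $e(T)$ are at most $200t^2/C$. For each $u\in T$, label $N_u$ as $\{x_{uv}:v\in T\setminus\{u\}\}$, and let $F$ be the set of all the edges $ux_{uv}$.

Let $\Lambda=\log(4+\vol(H)/t^2)\geq\log(0.4C)$ and $S=\lceil\Lambda^6\rceil$. From each $x_{uv}$, take one step of the simple random walk and then $S$ steps of the lazy random walk. After the first step, the law of the walk is $d(x)f_0(x)$ for some $f_0$ with $\|f_0\|^2\leq(0.4t)^{-2}$. By \eqref{eq:E2} and Cheeger's inequality, $Q$ has spectral gap at least $\delta^2/(4\Lambda^4)$. So the total variation distance between the end of the walk and the stationary distribution is at most $2^{\Lambda/2+1}e^{-\delta^2\Lambda^2/4}=o_C(1)$. We may therefore couple the walks from $x_{uv}$ and $x_{vu}$ so that they end at the same vertex with probability $1-o_C(1)$. Do this independently for the different pairs $\{u,v\}$.

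Let $\lambda(e)$ be the expected total number of times that the walks cross the edge $e$. Then $\lambda(xy)\leq h(x)+h(y)$, where $h=f+\sum_{i<S}Q^iPf$. The numbers $a_i=\|Q^iPf\|^2$ are non-increasing, with $a_0\leq200t^2/C$. By the claim, for each $j\geq0$, at most $9\delta^{-2}(j+8)^4$ of them lie in $(2^{-j-1}t^2,2^{-j}t^2]$ and are at least $128t^4/\vol(H)$. Therefore,
\[
\|h\|\leq\|f\|+\sum_{j>\log(C/400)}9\delta^{-2}(j+8)^42^{-j/2}t+\frac{12St}{\sqrt{2^\Lambda-4}}=o_C(1)t,
\]
and so $\sum_e\lambda(e)^2\leq2\|h\|^2=o_C(1)t^2$.

Discard a pair $\{u,v\}\subseteq T$ if $x_{uv}$ or $x_{vu}$ is in $T$, if its two walks end at different vertices, if they use an edge of $F$, or if they share an edge with a walk of another pair. The expected number of discarded pairs is at most
\[
2e(T)+o_C(1)t^2+\sum_{e\in F}\lambda(e)+\sum_e\lambda(e)^2=o_C(1)t^2,
\]
where we used the Cauchy-Schwarz inequality and $|F|\leq4t^2$. The remaining pairs are joined by edge disjoint walks. For large $C$, Lemma~\ref{lem:almost} completes the proof.
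\end{proof}

\section{Routing through random vertex sets}\label{sec:random}
We now turn to graphs with $O(t)$ vertices.

\subsection{Cuts in a random set}
\begin{lemma}\label{lem:sample}
Fix $C$. Let $|H|\leq Ct$ and $0\leq p\leq 1-1/C$, and let $U$ contain each vertex of $H$ independently with probability $1-p$. With high probability, for every $X\subseteq U$ there is some $X^*\subseteq V(H)$ with
\[
|X^*|=\frac{|X|}{1-p}+o(t)\qquad\text{and}\qquad e(X,U\setminus X)=(1-p)^2e(X^*,V(H)\setminus X^*)+o(t^2).
\]
\end{lemma}
\begin{proof}
Fix $\xi>0$ and take the partition from Theorem~\ref{thm:fk}. With high probability, $|U\cap V_i|=(1-p)|V_i|+o(t)$ for each $i$. Given $X$, let $X^*$ contain $\min\{|V_i|,\lfloor|X\cap V_i|/(1-p)\rfloor\}$ vertices from each $V_i$. Then $X^*$ has the required size, and applying Theorem~\ref{thm:fk} to both cuts gives the second equation with error at most $2\xi C^2t^2+o(t^2)$. As $\xi$ was arbitrary, the lemma follows.
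\end{proof}

By Chernoff's bound, we may assume whenever we use this lemma that $U$ contains $(1-p)|B|+o(t)$ vertices of $B$, for each set $B$ which is $V(H)$, a neighbourhood, or the common neighbourhood of two vertices. For $u\notin U$, we write $\nu_u$ for the uniform probability distribution on $N(u)\cap U$.

\subsection{From flows to paths}
\begin{lemma}\label{lem:round}
Fix $C$. Let $|H|\leq Ct$, let $T,U\subseteq V(H)$ be disjoint with $|T|\leq2t$, and let $\D$ be a set of pairs from $T$. Suppose that each $\pi\in\D$ is joined by a flow $f_\pi$ through $U$ of value $1-o(1)$, which uses no edge inside $T$. Suppose that $f_\pi$ puts at most $C/t^2$ on each edge inside $U$ and at most $C/t$ on any other edge, and that $\sum_\pi f_\pi(e)\leq1$ for each edge $e$. Then all but $o(t^2)$ pairs in $\D$ can be joined by edge disjoint paths through $U$ which use no edge inside $T$.
\end{lemma}
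\begin{proof}
We may assume that each $f_\pi$ is acyclic and has value at most $1$. Decompose it into weighted paths by walking randomly from its source, leaving each vertex along an edge chosen with probability proportional to its flow. Discard the paths for $\pi$ which visit a vertex through which $f_\pi$ sends less than $t^{-3/2}$. This loses total weight at most $|\D||H|t^{-3/2}=o(t^2)$. Fix a large $\ell$, and discard the paths of length at least $\ell$, losing weight at most $e(H)/\ell\leq C^2t^2/\ell$.

For each remaining path $P$ for $\pi$, give its weight to the set $\{\pi\}\cup E(P)$. This is a fractional matching in a hypergraph on $\D\cup E(H)$, and we check that any two vertices of this hypergraph lie together in weight $o(1)$. This is clear if one of them is in $\D$, so consider two edges $e,e'$ of $H$.

Suppose that both lie inside $U$. The remaining paths for $\pi$ which use $e$ and later $e'$ have weight at most $f_\pi(e)\cdot Ct^{-2}/t^{-3/2}$. Summing over $\pi$ and both orders gives at most $2Ct^{-1/2}$. If exactly one of the edges meets $T$, then at most $2t$ pairs can use it, giving weight at most $2C/t$. If both meet $T$, then at most one pair can use both, giving weight at most $C/t$.

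By Theorem~\ref{thm:kahn}, there is a matching of size at least $|\D|-C^2t^2/\ell-o(t^2)$. As $\ell$ was arbitrary, we are done.
\end{proof}

\subsection{Joining three vertices at a time}
The constant $0.4$ in \eqref{eq:E1} was chosen to lie between $1/3$ and $1/2$. We will need it to be less than $1/2$ when we decompose a $t$-minimal graph. Here we use that it is greater than $1/3$.

\begin{lemma}\label{lem:medium}
Fix $0<\alpha\leq1/4$ and $C$. Let $H$ be an $N$-vertex graph satisfying \eqref{eq:E1} for all partitions, where $100t/\alpha\leq N\leq Ct$. If at least $N/4$ vertices have degree at least $(1+\alpha)t$, then $H$ contains a $K_t$-immersion.
\end{lemma}
\begin{proof}
Let $A$ be the set of these vertices, and let $p=(1+\alpha/10)t/|A|\leq0.041\alpha$. Take $U$ as in Lemma~\ref{lem:sample}, and let $T=A\setminus U$. We may assume that $|T|=(1+\alpha/10)t+o(t)$, and that $d_U(u)\geq(1+\alpha/2)t\geq|T|$ for each $u\in T$.

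Given distinct $u_1,u_2,u_3\in T$, form a network on $U\cup\{u_1,u_2,u_3\}$. Each edge inside $U$ has capacity $c=6/|T|^2$, and each edge from $u_i$ to $U$ has capacity $2/d_U(u_i)$. Consider a cut separating $u_1$ from $u_2$ and $u_3$, with $X\subseteq U$ on the side of $u_1$. Its capacity is at least
\[
2-2\big(\nu_{u_1}(X)-\nu_{u_2}(X)\big)+c\cdot e(X,U\setminus X).
\]
Let $z=\min\{|X|,|U\setminus X|,t\}$. As each $\nu_{u_i}$ gives weight at most $1/t$ to each vertex, $\nu_{u_1}(X)-\nu_{u_2}(X)\leq z/t$. By Lemma~\ref{lem:sample} and \eqref{eq:E1},
\[
c\cdot e(X,U\setminus X)\geq\frac{2.4(1-p)^2}{(1+\alpha/10)^2}\cdot\frac zt-o(1)\geq\frac{2z}{t}-o(1).
\]
Thus the minimum cut separating any $u_i$ from the other two has capacity $2-o(1)$, as it is clearly at most $2$. Theorem~\ref{thm:lc} gives three flows, one for each pair, which together respect the capacities. Any two of their values sum to $2-o(1)$, so each has value $1+o(1)$.

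For each pair $\pi\subseteq T$, let $f_\pi$ be the average of its flows over the $|T|-2$ triples containing $\pi$. The total flow on an edge inside $U$ is at most $c\binom{|T|}{3}/(|T|-2)\leq1$. The total flow on an edge from $u\in T$ to $U$ is at most $(|T|-1)/d_U(u)\leq1$. The result now follows from Lemmas~\ref{lem:round} and~\ref{lem:almost}.
\end{proof}

\subsection{Joining two vertices at a time}
We now carry out step iii) of the sketch.

\begin{prop}\label{prop:pairs}
Fix $0<\eps<1$ and $M$. No $t$-minimal graph has at most $Mt$ vertices and minimum degree at least $(1+\eps)t$.
\end{prop}
\begin{proof}
Suppose that $G$ is such a graph, with $n$ vertices, and note that $n-t\geq\eps t$. For each missing pair $\pi=\{u,v\}$, let
\[
\theta_\pi=1-\frac\eps2\cdot\frac{d(u,v)}{n}.
\]
Suppose that a vertex $v$ lies in $y$ missing pairs. The sum of $d(u,v)$ over these pairs is the number of edges leaving $N(v)\cup\{v\}$. By Lemma~\ref{lem:minimal}(b), this is at least $\frac k2\min\{y,k\}\geq yt/(3M)$. Hence the average of $d(u,v)$ over all missing pairs is at least $t/(3M)$, and Lemma~\ref{lem:minimal}(a) gives
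\begin{equation}\label{eq:theta}
\sum_\pi\theta_\pi\leq\Big(1-\frac{\eps}{6M^2}\Big)\frac{(n-t)^2}{2}+O(t).
\end{equation}

Let $\gamma>0$ be small in terms of $\eps$ and $M$, and let $p=(1+\gamma)t/n$. Take $U$ as in Lemma~\ref{lem:sample}, let $T=V(G)\setminus U$, and let $\D$ be the set of missing pairs inside $T$. Then $|T|=(1+\gamma)t+o(t)$, and by Chebyshev's inequality we may assume that $\sum_{\pi\in\D}\theta_\pi=p^2\sum_\pi\theta_\pi+o(t^2)$. Set $c_\pi=2\theta_\pi/((1-p)^2t^2)$. By \eqref{eq:theta} and the choice of $\gamma$,
\begin{equation}\label{eq:share}
\sum_{\pi\in\D}c_\pi\leq\Big(1-\frac{\eps}{6M^2}\Big)\left(\frac{(1+\gamma)(n-t)}{n-(1+\gamma)t}\right)^2+o(1)\leq\Big(1-\frac{\eps}{6M^2}\Big)\left(\frac{1+\gamma}{1-\gamma/\eps}\right)^2+o(1)\leq1.
\end{equation}

For $\pi=\{u,v\}\in\D$, form a network on $U\cup\pi$. Each edge inside $U$ has capacity $c_\pi$, and the edges from $u$ and from $v$ to $U$ have capacities $1/d_U(u)$ and $1/d_U(v)$, respectively. The cut with $X\subseteq U$ on the side of $u$ has capacity $1-\Delta+c_\pi e(X,U\setminus X)$, where $\Delta=\nu_u(X)-\nu_v(X)$.

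Take $X^*$ from Lemma~\ref{lem:sample}, and let $x=|X^*|$ and $y=n-x$. As $d_U(u)$ and $d_U(v)$ are at least $(1-p)(1+\eps)t-o(t)$, we have
\[
\nu_u(X)\leq\frac{x}{(1+\eps)t}+o(1)\qquad\text{and}\qquad\nu_v(U\setminus X)\leq\frac{y}{(1+\eps)t}+o(1).
\]
Since $\Delta=\nu_u(X)+\nu_v(U\setminus X)-1$, it follows that $\Delta\leq\min\{x,y,n-t\}/((1+\eps)t)+o(1)$. Furthermore,
\[
\Delta\leq1-\sum_{w\in U}\min\{\nu_u(w),\nu_v(w)\}\leq1-\frac{d(u,v)}{n}+o(1).
\]
Both $1/(1+\eps)$ and $1-d(u,v)/n$ are at most $\theta_\pi$. Using Lemmas~\ref{lem:minimal}(b) and~\ref{lem:sample}, we conclude that
\[
\Delta\leq\frac{\theta_\pi}{t}\min\{x,y,t,n-t\}+o(1)\leq c_\pi e(X,U\setminus X)+o(1).
\]
Thus the network carries a $uv$-flow $f_\pi$ of value $1-o(1)$.

By \eqref{eq:share}, these flows put at most $1$ in total on each edge inside $U$. Each $u\in T$ has $d(u)\geq|T|$, so lies in at most $d_U(u)$ pairs of $\D$. Hence the flows also put at most $1$ on each edge from $T$ to $U$. By Lemma~\ref{lem:round}, and using the edges inside $T$ directly, we can join all but $o(t^2)$ pairs in $T$ by edge disjoint paths. Lemma~\ref{lem:almost} then gives a $K_t$-immersion in $G$, a contradiction.
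\end{proof}

\section{Clique immersions}\label{sec:proof}

\subsection{Finding vertices of low degree}
\begin{prop}\label{prop:low}
For each $0<\alpha\leq1/2$ there is some $M(\alpha)\geq4$ such that, in any $t$-minimal graph with $n\geq M(\alpha)t$ vertices, more than $n/2$ vertices have degree less than $(1+\alpha)t$.
\end{prop}
\begin{proof}
Let $L=200/\alpha$, choose $\delta>0$ with $50L\delta+96\delta/\alpha\leq1/4$, and set $M(\alpha)=1/\delta$. Suppose that the conclusion fails for $G$. Apply Lemma~\ref{lem:decomp}, and let $c$ be the number of edges between different parts. By minimality, and as $g(x)\geq0.49t\min\{x,t\}$,
\[
0.49\Phi-\frac{t^2}{2}\leq\sum_ig(|V_i|)-g(n)\leq c\leq4\delta tn+0.4\Phi.
\]
Since $t\leq\delta n$, this gives $\Phi\leq50\delta tn$ and $c\leq24\delta tn$.

At most $L\Phi/t\leq50L\delta n$ vertices therefore lie in parts of size less than $Lt$, and at most $96\delta n/\alpha$ vertices have $\alpha t/2$ or more neighbours outside their part. So at least $n/4$ vertices lie in a part of size at least $Lt$ and have at least $(1+\alpha/2)t$ neighbours in it. These vertices make up at least a quarter of some part. That part induces a $(\delta,t)$-expander $H$ with $|H|\geq Lt$ and $e(H)\leq m(|H|)+1\leq t|H|$. Depending on $|H|$, either Lemma~\ref{lem:large} or Lemma~\ref{lem:medium}, applied with $\alpha/2$, gives a $K_t$-immersion, a contradiction.
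\end{proof}

\subsection{Graphs with very few vertices}
\begin{lemma}\label{lem:small}
Every $t$-minimal graph has more than $t+t/200$ vertices.
\end{lemma}
\begin{proof}
Suppose that $G$ is $t$-minimal with $t+s$ vertices, where $1\leq s\leq t/200$. By Lemma~\ref{lem:minimal}, there are at most $3s^2$ missing pairs, and each vertex lies in at most $s$ of them. Partition $V(G)$ into $T$ and $S$ with $|T|=t$, and let $\mu(u)$ be the number of missing pairs inside $T$ which contain $u\in T$. As $d(u)\geq t-1$, we have $d_S(u)\geq\mu(u)$.

We choose $\mu(u)$ edges from each $u\in T$ to $S$. First consider, in turn, the vertices $u$ which lie in at most $s/4$ missing pairs of $G$. Each has at least $3s/4$ neighbours in $S$, and at any time at most $s/2$ vertices of $S$ lie in $12s$ chosen edges. So we can choose their edges with each vertex of $S$ in at most $12s$ of them. At most $24s$ vertices of $T$ remain, and we choose their edges arbitrarily. Each vertex of $S$ now lies in at most $36s$ chosen edges.

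Assign to each missing pair $uv$ in $T$ its own two chosen edges $ux$ and $vx'$. If $x\neq x'$, find $w\in T$ such that $xw$ and $x'w$ are edges which have not been chosen or used. This is possible, as each of $x$ and $x'$ rules out at most $72s+s$ vertices, and $146s<t$. With the edges inside $T$, these walks give a $K_t$-immersion, a contradiction.
\end{proof}

\subsection{Completing an almost complete graph}
For $T\subseteq V(G)$, let $G_T$ be $G$ with the edges inside $T$ deleted. Let $M_1=M(1/2)$ be the absolute constant from Proposition~\ref{prop:low}.

\begin{lemma}\label{lem:outside}
Let $G$ be an $n$-vertex $t$-minimal graph, and let $T$ be any set of $t$ vertices. Then the following hold.
\begin{enumerate}[label=\emph{(\alph*)}]
\item Some subgraph of $G_T$ has at most $M_1t$ vertices and at least $t^2/300$ edges.
\item If $V(G)=X\cup Y$ is a partition with $|X|,|Y|\geq t/10$, then $e_{G_T}(X,Y)\geq10^{-6}t^2$.
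\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $n\leq M_1t$, take $G_T$ itself, which has at least $k(n-t)\geq t^2/300$ edges by Lemma~\ref{lem:small}. Otherwise, Proposition~\ref{prop:low} gives $t$ vertices outside $T$ with degree less than $3t/2$. By Lemma~\ref{lem:minimal}(c), each lies in a clique of order at least $t/2-1$. If one of these cliques has at least $t/5$ vertices outside $T$, take $\lceil t/5\rceil$ of them. If not, each of our $t$ vertices has at least $t/4$ neighbours in $T$, and we take the edges between them and $T$.

(b) Let $a=|X\cap T|$, $b=|Y\cap T|$, $x=|X\setminus T|$ and $y=|Y\setminus T|$. We have $g(a)+g(b)-g(n)=m(t)-m(a)-m(b)\geq ab-1$. As at most $ab$ edges of the cut lie inside $T$, Lemma~\ref{lem:minimal}(b) gives
\[
e_{G_T}(X,Y)\geq\big(g(a+x)-g(a)\big)+\big(g(b+y)-g(b)\big)-1=\sum_{i=0}^{x-1}\max\{b-2-i,0\}+\sum_{i=0}^{y-1}\max\{a-2-i,0\}-1.
\]
By Lemma~\ref{lem:small} and symmetry, we may assume that $x\geq t/400$. Either $b\geq t/20$, or else $y\geq t/20$ and $a\geq t/2$. In both cases one of the sums is at least $(t/400-2)^2/2$, which suffices.
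\end{proof}

We can now carry out step ii) of the sketch.

\begin{prop}\label{prop:mindeg}
There is an absolute constant $0<\eps<1/2$ such that every $t$-minimal graph has minimum degree at least $(1+\eps)t$.
\end{prop}
\begin{proof}
Let $q=1/(400M_1)$, and choose positive constants $\theta$, $\beta$ and $\eps$ in that order, each sufficiently small in terms of $q$ and those before it. Suppose that a $t$-minimal graph $G$ has a vertex of degree less than $(1+\eps)t$. By Lemma~\ref{lem:minimal}(c), some set $T$ of $t$ vertices contains at most $2\eps t^2$ missing pairs. Let $\mu(u)$ be the number of these which contain $u\in T$, so that $\sum_u\mu(u)\leq4\eps t^2$. As $d(u)\geq t-1$, we can reserve $\mu(u)$ edges of $G_T$ at each $u\in T$.

We first find the skeleton. Delete the reserved edges from the subgraph in Lemma~\ref{lem:outside}(a). At least $t^2/400$ edges remain, so they contain a graph $Q_0$ with minimum degree at least $qt$ and at most $M_1t$ vertices. Keeping each edge with probability $\theta$ shows that there is some $Q\subseteq Q_0$ with $\theta d_{Q_0}(v)/2\leq d_Q(v)\leq2\theta d_{Q_0}(v)$ for each $v\in V(Q_0)$. In particular, $e(Q)\leq\theta M_1^2t^2$. By Theorem~\ref{thm:glw}, $Q$ contains an immersion of a complete graph whose set $R$ of branch vertices has size $\lceil\theta qt/20\rceil$.

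Let $H=G_T-E(Q)$. Then $d_H(u)\geq\mu(u)$ for $u\in T$, $d_H(w)\geq t/2$ for $w\notin T$, and $d_H(v)\geq qt/2$ for $v\in R$. As $T$ is independent in $H$, any set $Z$ has $e_H(Z)\leq|Z||Z\setminus T|$. Thus, whenever $|Z|\leq t/10$,
\begin{equation}\label{eq:smallset}
e_H(Z,V(H)\setminus Z)\geq\sum_{u\in Z\cap T}d_H(u)+\frac t4|Z\setminus T|.
\end{equation}

\begin{claim*}
There are edge disjoint paths in $H$ from $T$ to $R$, possibly of length zero, such that $\mu(u)$ of them start at each $u\in T$ and at most $\beta t$ of them end at each vertex of $R$.
\end{claim*}
\begin{proof}
By the integral max-flow min-cut theorem, it suffices to show that every partition $V(H)=X\cup Y$ satisfies
\[
e_H(X,Y)+\lfloor\beta t\rfloor|X\cap R|\geq\sum_{u\in X\cap T}\mu(u).
\]
The right hand side is at most $4\eps t^2$, so we may assume that $|X\cap R|<|R|/2$. If $|X|\leq t/10$, then the inequality follows from \eqref{eq:smallset}. If $|Y|\leq t/10$, then \eqref{eq:smallset} gives $e_H(X,Y)\geq|Y\cap R|qt/2\geq4\eps t^2$. Otherwise, Lemma~\ref{lem:outside}(b) gives $e_H(X,Y)\geq10^{-6}t^2-e(Q)\geq4\eps t^2$.
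\end{proof}

Assign to each missing pair $uv$ in $T$ its own two paths from the claim, one starting at $u$ and one at $v$, and let $z$ and $z'$ be their ends in $R$. Taking the pairs in turn, if $z\neq z'$ we join them by a path $zwz'$ of unused edges in the complete graph on $R$. We never use a vertex as $w$ more than $\beta t$ times. At each stage, at most $3\beta t$ edges have been used at any vertex of $R$, and at most $3\eps t/\beta$ vertices have been used as $w$ the maximum number of times. Since $6\beta t+3\eps t/\beta+2<|R|$, a suitable $w$ always exists.

Finally, replace these edges by the corresponding paths in $Q$. The missing pairs in $T$ are then joined by edge disjoint walks in $G_T$. Hence $G$ contains a $K_t$-immersion, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:colour}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
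Take $\eps$ from Proposition~\ref{prop:mindeg} and $M=M(\eps)$ from Proposition~\ref{prop:low}, and let $t$ be large. If the theorem fails for $t$, then there is a $t$-minimal graph $G$. By Proposition~\ref{prop:mindeg}, $G$ has minimum degree at least $(1+\eps)t$. By Proposition~\ref{prop:low}, it therefore has fewer than $Mt$ vertices. This contradicts Proposition~\ref{prop:pairs}.
\end{proof}

For the colouring bound we use Kempe chains, as in~\cite{AL,GLW}.

\begin{proof}[Proof of Corollary~\ref{cor:colour}]
By Theorem~\ref{thm:main}, a graph with no $K_t$-immersion has average degree less than $2t-4$, which gives the first statement. For the second, let its chromatic number be $\chi$, and pass to a minimal subgraph $G$ with this chromatic number. Take a vertex $v$ with $d_G(v)\leq2t-5$, and colour $G-v$ with $\chi-1$ colours. Every colour appears on $N(v)$, so the number $s$ of colours appearing there exactly once is at least $2(\chi-1)-(2t-5)$.

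If $i$ and $j$ are two such colours, then the corresponding neighbours of $v$ are joined by a path coloured only with $i$ and $j$. Indeed, otherwise we could swap these colours on one component and then colour $v$. The paths for different pairs of colours are edge disjoint, so with the edges at $v$ they form a $K_{s+1}$-immersion. Hence $s\leq t-2$, and so $2\chi\leq3t-5$.
\end{proof}

\section{Concluding remarks}\label{sec:final}
\textbf{Minimum degree.} Corollary~\ref{cor:colour} does not settle the conjecture of Lescure and Meyniel, and one might hope to close the gap using minimum degree alone. An example of Seymour, extended in~\cite{DDFMMS,CH}, shows that minimum degree $t-1$ does not force a $K_t$-immersion when $t\geq8$. Dvo\v{r}\'ak and Yepremyan~\cite{DY} asked whether minimum degree $t$ does. The following shows that this fails by a constant factor.

\begin{prop}\label{prop:example}
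For each integer $s\geq1$, there is a $(439s-1)$-regular graph with no $K_{434s}$-immersion.
\end{prop}
\begin{proof}
Form $B$ from a complete graph on $440s$ vertices by deleting the edges of $20$ vertex disjoint copies of $K_{s,21s}$. Let $P$ be the union of the smaller sides of these copies, so that $|P|=20s$. Take a disjoint copy $B'$ of $B$, with corresponding set $P'$, and add all edges between $P$ and $P'$. The resulting graph is $(439s-1)$-regular.

Suppose that it contains a $K_{434s}$-immersion, with $j\leq217s$ branch vertices in $B'$, say. Then $j(434s-j)\leq400s^2$, so $j<s$. Thus $B$ contains more than $433s$ branch vertices, and fewer than $7s$ other vertices. Let $A$ be the set of branch vertices in $P$, so that $a:=|A|>13s$. The number of edges leaving $A\cup V(B')$ is
\[
a(419s-a)+20s(20s-a)<a(419s-a)+140s^2.
\]
However, more than $a(433s-a)$ paths of the immersion leave this set. Hence $14sa<140s^2$, a contradiction.
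\end{proof}

For large $t$, the least minimum degree forcing a $K_t$-immersion therefore lies between $1.01t$ and $2t-4$. It would be interesting to determine it asymptotically.

\textbf{Small cliques.} Our proof needs $t$ to be very large. The statement of Theorem~\ref{thm:main} also holds for $t\leq5$, as this many edges then force a subdivision of $K_t$, with the case $t=5$ being a theorem of Mader~\cite{mader98}. We expect that it holds for every $t$.

\textbf{Strong immersions.} An immersion is \emph{strong} if no path has a branch vertex in its interior. The bounds in~\cite{DDFMMS,DY} hold for strong immersions. Several of our arguments do send paths through branch vertices, and we do not know whether Theorem~\ref{thm:main} remains true in this setting.

\end{document}
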